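\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Rational maps with bi-Lipschitz equivalent Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fatou \cite[Section 43]{Fa} proved that a Julia set which is a smooth curve must be a circle or an arc of a circle. From their study of maps with real multipliers, Eremenko and van Strien \cite{EvS} deduced that a Julia set lies in a circle as soon as one relatively open piece of it lies in a smooth curve. Thus a small piece, known only up to a diffeomorphism, carries global information about the map. Quasiconformal maps retain much less, since all Julia sets in one hyperbolic component are quasiconformally equivalent. Between these two classes lie the bi-Lipschitz maps. They preserve the Hausdorff dimension, and Falconer and Marsh \cite{FM1} showed that for hyperbolic Julia sets which are Jordan curves they preserve nothing else.

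We show that in all other cases the bi-Lipschitz type of a piece of a hyperbolic Julia set determines the map, up to an algebraic correspondence.

All rational maps below have degree at least two. A map is {\em hyperbolic} if it is expanding on its Julia set. Two maps $f$ and $g$ are {\em intertwined} if some irreducible algebraic curve in $\bar\C\times\bar\C$, neither horizontal nor vertical, is invariant under $(f^a,g^b)$ for some $a,b\geq1$. We put $\bar g(z)=\overline{g(\bar z)}$.

\begin{thm}\label{main}
For hyperbolic rational maps $f$ and $g$ the following are equivalent.

\noindent
(i) There is a bi-Lipschitz homeomorphism $h\colon U\to V$ between open subsets of the sphere such that $h(U\cap J(f))=V\cap J(g)\neq\emptyset$.

\noindent
(ii) Either $J(f)$ and $J(g)$ are Jordan curves of the same Hausdorff dimension, or $f$ is intertwined with $g$ or with $\bar g$.

In the last case some conformal or anticonformal map satisfies (i), and $(\deg f)^a=(\deg g)^b$ for some $a,b\geq 1$.
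\end{thm}

\begin{cor}\label{quad}
Let $z^2+c$ and $z^2+c'$ be hyperbolic, with $c$ outside the main cardioid. Then these maps satisfy (i) if and only if $c'=c$ or $c'=\bar c$.
\end{cor}

For many disconnected Julia sets, including all Cantor sets, $h$ need only be defined on the Julia set.

\begin{thm}\label{cantor}
Let $f$ and $g$ be hyperbolic, and suppose that some component of $J(f)$ is a point. If a non-empty relatively open subset of $J(f)$ is bi-Lipschitz homeomorphic to a relatively open subset of $J(g)$, then $f$ is intertwined with $g$ or with $\bar g$.
\end{thm}

This gives a metric version of the theorem of Eremenko and van Strien.

\begin{cor}\label{real}
Let $f$ and $g$ be hyperbolic, and let $J(g)$ be a Cantor subset of a circle. If non-empty relatively open subsets of $J(f)$ and $J(g)$ are bi-Lipschitz homeomorphic, then $J(f)$ lies in a circle, and all repelling cycles of $f$ have real multipliers.
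\end{cor}

\noindent
{\em Remarks.} When $h$ is a $C^1$ diffeomorphism, the implication from (i) to (ii) is contained in a theorem of Ji and Xie \cite{JX}. Their paper continues the work of Levin \cite{Le}, Levin and Przytycki \cite{LP}, Luo \cite{Lu}, and Dujardin, Favre and Gauthier \cite{DFG} on conformal maps between Julia sets. In our setting there is no derivative to work with: the Julia sets have zero area, and $h$ itself is not rigid (Example 1).

When $h$ conjugates $f$ to $g$, the conclusion follows from a theorem of Sullivan \cite{Su}. For Sierpi\'nski carpets it is essentially due to Bonk, Lyubich and Merenkov \cite{BLM}, who treat quasisymmetric maps, and we rely on their work in that case.

For Cantor sets, obstructions to bi-Lipschitz equivalence other than the dimension were found by Cooper and Pignataro \cite{CP} and by Falconer and Marsh \cite{FM2}; see Xi \cite{Xi} for self-conformal sets. From \cite{CP,FM2} we borrow the idea of magnifying $h$ until it preserves a measure. The comparison of densities attached to different backward orbits goes back to Sullivan. The main new step is Lemma~\ref{rigid}, which extracts a conjugacy between invariant Cantor sets from a map that is not assumed to respect the dynamics.

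Hyperbolicity is used throughout, and we do not know what happens without it.

Theorems \ref{main} and \ref{cantor} are proved in Section 1. Section 2 contains the proofs of the corollaries and some examples.

\section{Proof of Theorem 1}

Suppose that $f$ and $g$ are intertwined. Let $T$ be the map induced on the normalization of the invariant curve, and let $P_1,P_2$ be the two projections. Then $\deg T=(\deg f)^a=(\deg g)^b$ and $P_1^{-1}(J(f))=J(T)=P_2^{-1}(J(g))$. So a branch of $P_2P_1^{-1}$ is a conformal map satisfying (i). If both Julia sets are Jordan curves of the same dimension, then they are bi-Lipschitz equivalent by \cite{FM1}. As they are quasicircles, the equivalence extends to the sphere \cite{Ge}. Thus (ii) implies (i).

A hyperbolic Julia set which is an arc near one of its points is a Jordan curve. Indeed, the map is a local homeomorphism on its Julia set, and an iterate sends any open piece onto the whole set. So if (i) holds and one Julia set is a Jordan curve, then so is the other, and the dimensions agree. {\em From now on neither Julia set is a Jordan curve.} By hyperbolicity, neither is an arc or the sphere.

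We choose coordinates in which both Julia sets are bounded. We shall freely replace $f$ and $g$ by iterates, restrict $h$, and compose it with inverse branches of $f$ and iterates of $g$. In particular we may fix $R>0$ such that, on each disc $D(z,2R)$ with $z\in J(f)$, all branches of $f^{-n}$ are univalent and have derivative at most $2^{-n}$ in modulus, and likewise for $g$. The notation $A\asymp B$ means that $A/B$ lies between two positive constants.

\subsection{Models and zooms}

Let $E$ be a component of $J(f)$, not a point, with $f(E)=E$. By a theorem of McMullen \cite[Theorem 3.4]{Mc}, a quasiconformal homeomorphism of the sphere conjugates $f|E$ to the restriction of a rational map $f_E$ to its Julia set. Since $f$ is expanding on $E$, the map $f_E$ is hyperbolic. So $E$ is locally connected, and only finitely many of its complementary components have diameter greater than a given positive number. These components are simply connected John domains \cite{Mi}, so only finitely many prime ends of each of them land at a given point.

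Near $E$ the map $f$ is a local homeomorphism preserving $E$ and its complement, so it acts on the prime ends. Each circle of prime ends is eventually periodic. On an invariant circle the action is conjugate to $t\mapsto pt$ on $\R/\Z$, for some $p\geq2$.

A {\em model} of $f$ is a compact metric space $(\Sigma,d)$ with maps $F\colon\Sigma\to\Sigma$ and $\Pi\colon\Sigma\to J(f)$, of one of two kinds.

\smallskip\noindent
(a) $\Sigma$ is $J(f)$ or $E$, with the Euclidean metric, $F=f$, and $\Pi$ is the inclusion.

\smallskip\noindent
(b) $\Sigma=\R/\Z$ is an invariant circle of prime ends of $E$, $F(t)=pt$, and $\Pi$ is the landing map. The {\em size} of an arc $I$ is $\diam\Pi(I)$, and $d(s,t)$ is the smaller of the sizes of the two arcs joining $s$ and $t$.

\smallskip
In both cases $F$ is a covering, and every non-empty open set is mapped onto $\Sigma$ by some iterate. There is $r_0<R/4$ such that all branches $\phi$ of $F^{-n}$ are defined on every ball $B(x,r_0)$. We call $n$ the {\em order} of $\phi$. We have $\Pi\phi=\tilde\phi\Pi$ for a branch $\tilde\phi$ of $f^{-n}$, and different $\phi$ give different $\tilde\phi$. By Koebe's theorem, $\phi$ multiplies distances by a factor $\asymp|D\tilde\phi(\Pi x)|$. Passing to an iterate, we may assume that this factor is at most $1/2$ when $n\geq1$.

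By Bowen's theory \cite{PU} there are $\delta>0$ and a measure $\nu$ on $\Sigma$, equivalent to an ergodic invariant measure, such that
$$\nu(B(x,r))\asymp r^\delta,\qquad \phi^*\nu=|D\tilde\phi\circ\Pi|^\delta\,\nu .$$

Now let $(\Sigma,F,\Pi)$ and $(\Sigma',G,\Pi')$ be models of $f$ and $g$, and let $h$ be a bi-Lipschitz homeomorphism between open subsets of $\Sigma$ and $\Sigma'$. Then the two models have the same $\delta$, and $h_*\nu\asymp\nu'$. Inverse branches of iterates of $G$ will be denoted by $\chi$.

Fix a ball $B=B(x_0,r_1)$ in $\Sigma$ and a number $\eta>0$, with $r_1$ and $\eta$ much smaller than $r_0$. Fix also an open set $U_0$ with compact closure in the domain of $h$. Let $\phi$ be an inverse branch of large order with $\phi(B)\subset U_0$. Take the largest $n$ such that $\diam G^jh\phi(B)\leq\eta$ for all $j\leq n$. The map
$$H=G^nh\phi\colon B\to\Sigma'$$
will be called a {\em zoom} of $h$. We have $\diam H(B)\asymp1$. By bounded distortion there is $L$ such that every zoom is $L$-bi-Lipschitz and
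\begin{equation}\label{open}
H(B(x,s))\supset B(H(x),s/L)\quad\text{whenever } B(x,s)\subset B.
\end{equation}
So the closure $\cZ$ of the set of zooms in the uniform topology is compact, and its elements have the same properties. If $H\in\cZ$ and $\phi(\bar B)\subset B$, then
\begin{equation}\label{child}
H\phi=\chi H_1\quad\text{for some }H_1\in\cZ\text{ and some inverse branch }\chi .
\end{equation}
This is clear for zooms, and it passes to limits because the order of $\chi$ is bounded in terms of $\phi$.

When $h$ is induced by a bi-Lipschitz map of a plane domain and $\eta$ is small, the formula $g^nh\tilde\phi$ extends the zooms to uniformly bi-Lipschitz maps of the disc $D(\Pi x_0,2r_1)$.

\subsection{The measures attached to backward orbits}

A {\em past} at $x\in\Sigma$ is a backward orbit $a=(x,x_{-1},x_{-2},\ldots)$. It determines branches $\phi_n$ of $F^{-n}$ on $B(x,r_0)$, and so a past at each nearby point. By Koebe's theorem the limit
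$$\psi_a=\lim_{n\to\infty}\frac{\tilde\phi_n-\tilde\phi_n(\Pi x)}{D\tilde\phi_n(\Pi x)}$$
exists on $D(\Pi x,R)$, is univalent, and depends continuously on $a$. Put
$$\nu_a=|D\psi_a\circ\Pi|^\delta\,\nu .$$
This is the limit of the normalized measures $\phi_n^*\nu$.

A {\em weighted past} is a pair $\beta=(a,\mu)$, where $\mu$ is a positive multiple of $\nu_a$. For $c>0$ we write $c\beta=(a,c\mu)$. Let $\phi$ be an inverse branch, possibly of order zero, at a point $x'$ with $d(\phi(x'),x)<r_0/2$. Following first $\phi$ and then $a$ gives a past $a\phi$ at $x'$, and a weighted past $\beta\phi=(a\phi,\phi^*\mu)$. The map $\beta\mapsto\beta\phi$ is continuous and injective.

We use the following theorem of Levin \cite{Le}; see also \cite[\S2.2]{DFG}. {\em Suppose that $J(f)$ is not the sphere, a circle or an arc of a circle. Let $\sigma_n$ be holomorphic maps of a disc $D$ which meets $J(f)$, with $\sigma_n^{-1}(J(f))=D\cap J(f)$. If $\sigma_n$ converge to a non-constant map, then only finitely many of them are distinct.}

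\begin{lemma}\label{inj}
If $a$ and $b$ are different pasts at $x$, then $\psi_a\neq\psi_b$.
\end{lemma}

\begin{proof}
Suppose that $\psi_a=\psi_b$. Let $z_n$ and $z_n^*$ be the images under $\Pi$ of the $n$-th terms of $a$ and $b$. Let $a_n$ and $b_n$ be the pasts obtained by deleting the first $n$ terms. Put $\kappa_n=Df^n(z_n)/Df^n(z_n^*)$. By symmetry we may assume that $|\kappa_n|\leq1$ for infinitely many $n$. For these $n$ the map
$$\sigma_n=\psi_{b_n}^{-1}\circ(\kappa_n\psi_{a_n})$$
is univalent on a disc of fixed radius about $z_n$. Near $z_n$ we have $\psi_af^n=Df^n(z_n)\psi_{a_n}$, and similarly for $b$. Hence $f^n\sigma_n=f^n$ near $z_n$, and so on the whole disc.

It follows that $\sigma_n$ preserves $J(f)$ and the measure of maximal entropy. This measure has support $J(f)$ and no atoms, so $\kappa_n$ stays away from $0$. Along a subsequence, $z_n$ converge and $\sigma_n$ converge to a non-constant map. By Levin's theorem, $\sigma_n=\sigma_m$ for some $n$ and arbitrarily large $m$. Then
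$$z^*_{m-n}=f^n\sigma_m(z_m)=f^n\sigma_n(z_m)=f^n(z_m)=z_{m-n}.$$
So $z_j^*=z_j$ for all $j$, and $a=b$.
\end{proof}

The next lemma says that finitely many measurements determine a weighted past.

\begin{lemma}\label{measure}
For every $r>0$ there is $\epsilon>0$ with the following property. Let $(a,\mu)$ and $(b,\mu^*)$ be weighted pasts at $x$, and let $B_1\subset B(x,r_0/2)$ be a ball of radius $r$. Suppose that every point of $B_1$ lies within distance $\epsilon$ of a set $C$ with $\diam C<\epsilon$ and $\mu(C)=\mu^*(C)>0$. Then $(a,\mu)=(b,\mu^*)$.
\end{lemma}

\begin{proof}
If $a=b$, then clearly $\mu=\mu^*$. Suppose that there is a sequence of examples with $a\neq b$ and $\epsilon\to0$. Passing to a subsequence and shrinking $r$, we may assume that $B_1$ is fixed and that $x$ converges.

Write $a=a^0\phi$ and $b=b^0\phi$, where $a^0$ and $b^0$ are pasts at the same point with different first steps. Such pairs $(a^0,b^0)$ form a compact set. By Lemma~\ref{inj}, the functions $\log(D\psi_{a^0}/D\psi_{b^0})$ form a compact family with no constant member. So on the discs of radius $R/2$ they take no value more than $k$ times, for some $k$. Composing with $\tilde\phi$, we see that
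$$v=\log(D\psi_a/D\psi_b)$$
takes no value more than $k$ times on $D(\Pi x,R/2)$. It vanishes at $\Pi x$. Let $M$ be the maximum of $|v|$ on $D(\Pi x,R/4)$. By Cartwright's theorem on $k$-valent functions \cite{Ha}, a subsequence of $v/M$ converges to a non-constant holomorphic function $w$.

The logarithm of $d\mu/d\mu^*$ equals $\delta\operatorname{Re}v\circ\Pi$ plus a constant. On each of the sets $C$ it takes a non-negative and a non-positive value. In the limit, $\operatorname{Re}w$ is constant on $\Pi(B_1)$. Hence there is a smaller ball $B_2\subset B_1$ such that $\Pi(B_2)$ lies in a smooth analytic arc $\Gamma$.

Some iterate maps $B_2$ onto $\Sigma$. So $\Sigma$ is covered by finitely many open sets whose images under $\Pi$ lie in smooth analytic arcs. For every past $a$ and all large $n$, the set $\tilde\phi_n\Pi(B_2)$ lies in one of these arcs, and its diameter tends to zero. Therefore $\psi_a\Pi(B_2)$ lies in a straight line. Since $\Pi(B_2)$ is infinite, so does $\psi_a(\Gamma)$.

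The same holds for $b$, so $\operatorname{Im}v$ is constant on $\Gamma$. Thus $w$ is constant on $\Pi(B_2)$, a contradiction.
\end{proof}

For inverse branches $\phi_1,\phi_2$ and a word $u=i_1\ldots i_k$ in the letters $1,2$, we put $\phi_u=\phi_{i_1}\cdots\phi_{i_k}$.

\begin{lemma}\label{twin}
Let $\phi_1\neq\phi_2$ be branches of $F^{-m}$, and let $\chi_1\neq\chi_2$ be branches of $G^{-n}$, each pair mapping a small ball into itself. Suppose that for every word $u$ the multipliers of $\tilde\phi_u$ and $\tilde\chi_u$ at their fixed points have the same modulus. Then $f$ is intertwined with $g$ or $\bar g$.

The assumption on the multipliers holds if $H\phi_i=\chi_iH$, $i=1,2$, for some bi-Lipschitz map $H$ of the first ball into the second.
\end{lemma}

\begin{proof}
The last statement follows by comparing the diameters of the images of the first ball under $\phi_u^j$ and $H\phi_u^j$ as $j\to\infty$.

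The maps $\tilde\phi_1,\tilde\phi_2$ send a disc into itself and have disjoint images, so they define a Cantor repeller. It is non-linear, which means that the maps cannot be made affine by conformal charts. Otherwise all pasts along the repeller would give the same $\psi_a$, contrary to Lemma~\ref{inj}. The same holds for $\tilde\chi_1,\tilde\chi_2$.

Sullivan's theorem \cite{Su}, proved in \cite{PU,MPU}, states that a conjugacy between non-linear conformal repellers which preserves the moduli of the multipliers extends to a conformal or anticonformal map $\sigma$ of a neighbourhood. Replacing $g$ by $\bar g$ if necessary, we may assume that $\sigma$ is holomorphic on a small disc $D$ about the fixed point of $\tilde\phi_1$. For large $k$, the maps $\tilde\phi_u$ with $u=1^k1$ and $u=1^k2$ send $D$ into itself. By the identity theorem, $\sigma\tilde\phi_u=\tilde\chi_u\sigma$ on $D$.

We now apply a theorem of Inou \cite{In}, in the form given by Ji and Xie \cite[Theorem 2.1]{JX}. {\em Let $f_1,g_1$ be rational maps which are not Latt\`es maps, and let $D'$ be an open subset of a domain $D$. Suppose that $f_1\colon D'\to D$ is not injective and has a repelling fixed point. If $\sigma$ is non-constant and holomorphic on $D$, and $\sigma f_1=g_1\sigma$ on $D'$, then the graph of $\sigma$ lies in an irreducible algebraic curve invariant under $(f_1,g_1)$.} We take $f_1=f^{m(k+1)}$ and $g_1=g^{n(k+1)}$, and let $D'$ be the union of the two images of $D$.
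\end{proof}

We shall twice use the following remark. In a finite directed graph with two edges leaving each vertex, some vertex lies on two closed paths which begin with different edges. Indeed, any vertex of a terminal strongly connected component will do.

\subsection{Zooms which preserve a measure}

Call a compact set $C\subset B$ {\em rigid} if $\nu(C)>0$ and $H(C)$ takes only finitely many values as $H$ runs over the zooms.

\begin{lemma}\label{rigid}
If every non-empty open subset of $B$ contains a rigid set, then $f$ is intertwined with $g$ or $\bar g$.
\end{lemma}

\begin{proof}
{\em Step 1: patterns and states.} Choose rigid sets $C_1,\ldots,C_N$ of diameter less than $\epsilon$, whose union is $\epsilon$-dense in $B(x_0,r_1/2)$. The {\em pattern} of $H\in\cZ$ is
$$\pi(H)=(H(C_1),\ldots,H(C_N)).$$
It takes finitely many values on $\cZ$, and so it is locally constant. For each pattern $\pi$ fix a point $y_\pi$ in its first set.

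A {\em state} is a triple $(a,H,\beta)$, where $a$ is a past at $x_0$, $H\in\cZ$, and $\beta=(b,\mu)$ is a weighted past of $G$ at $y_{\pi(H)}$ such that
$$H_*\nu_a=\mu\quad\text{on } H(B).$$
The density of $\mu$ is then $\asymp1$, so the states form a compact set.

By (\ref{open}), the sets $H(C_j)$ are $L\epsilon$-dense in a ball of radius $r_1/(2L)$. We take $\epsilon$ so small that Lemma~\ref{measure} applies in both models. Since $\mu(H(C_j))=\nu_a(C_j)$, we obtain:
\begin{equation}\label{det}
\text{in a state, }(a,\pi)\text{ determines }\beta,\text{ and }(b,\pi)\text{ determines }a.
\end{equation}

{\em Step 2: states exist.} Let $\theta\asymp1$ be the density of $h^*\nu'$ with respect to $\nu$. Choose a Lebesgue point $x\in U_0$ of $\theta$ whose orbit enters $B(x_0,r_1/2)$ infinitely often. The corresponding inverse branches $\phi^{(k)}$ satisfy $x\in\phi^{(k)}(B)$, so $\theta\circ\phi^{(k)}\to\theta(x)$ in $L^1(B)$. Write $h\phi^{(k)}=\chi^{(k)}H_k$, where $H_k$ is a zoom. Then
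$$(H_k)_*\,(\phi^{(k)})^*(\theta\nu)=(\chi^{(k)})^*\nu'\quad\text{on } H_k(B).$$
Along a subsequence, $H_k\to H$, and the backward orbits given by $\phi^{(k)}$ and $\chi^{(k)}$ converge to pasts $a$ and $b$. Normalizing both sides and passing to the limit, we find that $H_*\nu_a$ is a positive multiple of $\nu'_b$ on $H(B)$.

{\em Step 3: children.} Fix two different branches $\phi_1,\phi_2$ of the same order which map $\bar B$ into $B$. We take this order so large that the branch $\chi$ in (\ref{child}) always has positive order. For a word $u$ write $au$ for the past $a\phi_u$, and define $s_u(a)>0$ by
$$\phi_u^*\nu_a=s_u(a)\,\nu_{au}.$$
A state $(ai,H_1,\beta_1)$, where $i\in\{1,2\}$, is a {\em child} of $(a,H,\beta)$ if, for some inverse branch $\chi$,
$$H\phi_i=\chi H_1,\qquad \beta_1=s_i(a)^{-1}\beta\chi .$$
By (\ref{child}), every state has a child for each $i$. The relation of being a child is closed.

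Let $\cS$ be the compact set of states which have an infinite chain of ancestors. The past $a$ of such a state is a left-infinite word in the letters $1,2$. By compactness, every left-infinite word occurs. Let $A_\pi$ be the closed set of words which occur in $\cS$ with pattern $\pi$. By (\ref{det}), on $A_\pi$ the weighted past $\beta$ is a function $\beta_\pi(a)$. This function has a compact graph, so it is continuous.

Consider equations of the form
\begin{equation}\label{coin}
\beta_{\pi'}(a)=\beta_\pi(a)\chi ,
\end{equation}
where $\chi$ is an inverse branch at $y_{\pi'}$ with $d(\chi(y_{\pi'}),y_\pi)<r_0/2$. All the measures $\beta_\pi(a)$ have density $\asymp1$, so (\ref{coin}) can hold only when $\chi$ has bounded order. Thus the sets $A_\pi$ and the solution sets of the equations (\ref{coin}) form a finite family of closed sets.

By shrinking a cylinder finitely many times, we find a word $v$ such that the set $W$ of left-infinite words ending with $v$ is contained in, or disjoint from, each member of this family. Let $P$ be the set of patterns $\pi$ with $W\subset A_\pi$. It is not empty.

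{\em Step 4: a finite graph.} Put $u_1=1v$ and $u_2=2v$, and fix $i\in\{1,2\}$ and $\pi_1\in P$. For $a\in W$, take a state in $\cS$ with past $au_i$ and pattern $\pi_1$, and go back $|u_i|$ generations. This gives $\pi\in P$ and a branch $\chi$ of bounded positive order such that
\begin{equation}\label{back}
\beta_{\pi_1}(au_i)=s_{u_i}(a)^{-1}\beta_\pi(a)\chi,\qquad d(\chi(y_{\pi_1}),y_\pi)\leq\eta .
\end{equation}
For each pair $(\pi,\chi)$, the set of $a\in W$ satisfying (\ref{back}) is closed.

We claim that two such sets are equal or disjoint. Suppose that $(\pi,\chi)$ and $(\pi',\chi')$ both satisfy (\ref{back}) at some $a$, and that the order of $\chi$ is at least that of $\chi'$. Then $\beta_\pi(a)\chi=\beta_{\pi'}(a)\chi'$. So $\chi=\chi''\chi'$ for some branch $\chi''$, and $\beta_{\pi'}(a)=\beta_\pi(a)\chi''$. This is an equation of the form (\ref{coin}). It therefore holds on all of $W$, which proves the claim.

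Consequently $(\pi,\chi)$ in (\ref{back}) can be chosen as a locally constant function of $a$. From now on we consider only words $a$ which are left-infinite products of the factors $u_1,u_2$. For them the chosen pair depends only on $i$, $\pi_1$ and the last $M$ factors of $a$, for some $M$.

Form a graph whose vertices are the pairs $(w,\pi)$, where $w$ is a product of $M$ factors and $\pi\in P$. Given a vertex $(w,\pi_1)$ and $j\in\{1,2\}$, write $u_jw=w'u_i$. Draw an edge from $(w,\pi_1)$ to $(w',\pi)$, where $(\pi,\chi)$ is the pair chosen for $i$, $\pi_1$ and the words ending with $w'$.

Some vertex $(w,\pi)$ lies on two closed paths which begin with different edges. We concatenate these paths in the two possible orders, and compose the relations (\ref{back}) along the results. This gives words $v_1\neq v_2$ of the same length, and branches $\chi_1,\chi_2$ of the same order, with the following property. If $a$ ends with $w$, then so does $av_i$, and
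\begin{equation}\label{loop}
\beta_\pi(av_i)=s_{v_i}(a)^{-1}\beta_\pi(a)\chi_i,\qquad i=1,2.
\end{equation}
Every branch in (\ref{back}) contracts by a factor of at least $2$. So $d(\chi_i(y_\pi),y_\pi)\leq2\eta$, and $\chi_i$ maps $B(y_\pi,5\eta)$ into itself. Since $av_1\neq av_2$, the second part of (\ref{det}) shows that $\chi_1\neq\chi_2$.

Finally, let $u$ be any product of the words $v_1,v_2$, and let $\chi$ be the corresponding composition of $\chi_1,\chi_2$. Apply (\ref{loop}) to the periodic word $a=\ldots uuu$, and let $\mu$ be the measure of $\beta_\pi(a)$. Since $au=a$, we get
$$\phi_u^*\nu_a=s_u(a)\,\nu_a,\qquad \chi^*\mu=s_u(a)\,\mu .$$
Comparing the densities at the fixed points, we see that the multipliers of $\tilde\phi_u$ and $\tilde\chi$ both have modulus $s_u(a)^{1/\delta}$. So Lemma~\ref{twin} applies to $\phi_{v_1},\phi_{v_2}$ and $\chi_1,\chi_2$.
\end{proof}

\subsection{The case that $J(f)$ has a point component}

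{\em Proof of Theorem \ref{cantor}.} Neither Julia set is a Jordan curve. We use the models $\Sigma=J(f)$ and $\Sigma'=J(g)$. A point component has arbitrarily small neighbourhoods which are both open and closed in $J(f)$. Pulling them back, we find a non-empty open and closed set $C$ inside any non-empty open subset of $B$.

By (\ref{open}), the distance from $H(C)$ to $J(g)\setminus H(C)$ has a positive lower bound which does not depend on the zoom $H$. A compact metric space has only finitely many subsets with a given lower bound of this kind. So $C$ is rigid, and Lemma~\ref{rigid} applies. \qed

\subsection{The case that $J(f)$ has no point components}

We return to Theorem~\ref{main}. By Theorem~\ref{cantor}, applied to $h$ and to $h^{-1}$, we may assume that neither Julia set has a point component.

Then neither Julia set has arbitrarily small non-empty open and closed subsets. Indeed, some inverse branch would map such a subset into itself, and the fixed point of this branch would be a component. This has two consequences.

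First, {\em the diameters of the components of the Julia set are bounded below}, because a small component has a small open and closed neighbourhood.

Second, {\em every periodic Fatou component is simply connected}. Otherwise it is infinitely connected. The postcritical set accumulates only at the attracting cycles. So the component contains a Jordan curve bounding a disc which meets the Julia set and misses the postcritical set. The pullbacks of this disc cut out arbitrarily small open and closed sets.

Let $\Omega$ be a periodic Fatou component of $f$. We may assume that $U$ is a disc which meets $\partial\Omega$. A component of $U\cap\Omega$ is mapped by $h$ into a Fatou component of $g$, and some iterate of $g$ maps the latter onto a periodic component $\Omega'$. Composing $h$ with this iterate and shrinking $U$, we may assume that $h$ sends a point of $\partial\Omega$ to a point of $\partial\Omega'$.

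We pass to iterates for which $\Omega$ and $\Omega'$ are invariant. Let $E$ and $E'$ be the components of the Julia sets containing $\partial\Omega$ and $\partial\Omega'$. They are invariant and locally connected. After shrinking $U$ again, we have
$$h(U\cap E)=h(U)\cap E'\neq\emptyset .$$
We distinguish three cases: $E$ is a Jordan curve, a Sierpi\'nski carpet, or neither.

\begin{lemma}\label{corner}
If $E$ is neither a Jordan curve nor a Sierpi\'nski carpet, then $f$ is intertwined with $g$ or $\bar g$.
\end{lemma}

\begin{proof}
Here $\Pi$ denotes the landing map on all the prime ends of $E$. Call a pair $(s,t)$ of prime ends with $\Pi(s)=\Pi(t)$ a {\em corner} if there are an arc $S$ with $s$ in its interior and an arc $T$ with endpoint $t$ such that
$$\Pi(T\setminus\{t\})\cap\Pi(S)=\emptyset .$$
It is an {\em $r$-corner} if $T$ and both components of $S\setminus\{s\}$ can be chosen of size at least $r$.

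{\em There are only finitely many $r$-corners.} They lie on finitely many circles of prime ends, on which $\Pi$ is finite-to-one. Suppose that there are infinitely many. Then we can find $r$-corners $(s_n,t_n)$ such that $s_n$ and $t_n$ converge, the $t_n$ are distinct, and the arcs $T_n$ all lie on the same side of $t_n$. For large $m\neq n$ we have $s_m\in S_n$ and $s_n\in S_m$. One of $t_m,t_n$ lies in the arc $T$ belonging to the other, which contradicts the definition. The same argument applies to $E'$.

{\em Corners exist.} Since $E$ is not a carpet, Whyburn's theorem \cite{Wh} shows that two different prime ends $\xi,\xi^*$ land at the same point $z$. Choose disjoint small closed arcs $I,I^*$ around them, containing no other prime ends which land at $z$. Let $N,N^*$ be disjoint domains cut off by crosscuts joining the endpoints of these arcs.

Suppose first that there are $t\in I^*$ arbitrarily close to $\xi^*$ with $\Pi(t)\notin\Pi(I)$. These $t$ form an open set, and one of its components has an endpoint $t_0$ as close to $\xi^*$ as we wish. Then $\Pi(t_0)=\Pi(s)$ for some $s\in I$ close to $\xi$, and $(s,t_0)$ is a corner. The same holds with $I$ and $I^*$ interchanged.

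In the remaining case there is a disc $\Delta$ about $z$ in which $\partial N$ and $\partial N^*$ coincide, and all their points in $\Delta$ are accessible from both $N$ and $N^*$. A component of $\Delta\setminus(\bar N\cup\bar N^*)$ would have three accessible boundary points in this common boundary. This would give a planar embedding of the graph $K_{3,3}$. So $\Delta\subset\bar N\cup\bar N^*$, and $\Delta$ meets at most two complementary components of $E$.

It follows that $f_E$ has at most two Fatou components. Each is simply connected and completely invariant under $f_E^2$, so it contains half of the critical points of $f_E^2$. Hence there are exactly two, and the Julia set of the hyperbolic map $f_E$ is a Jordan curve. This is contrary to our assumption.

Iterates of $f$ send corners to corners. So some periodic circle of prime ends $\Sigma$ contains a member of a corner, and we may assume that $\Sigma$ is invariant. Composing $h$ with an inverse branch of $f$ along $E$ and an iterate of $g$, we may assume that $h$ takes an arc of $\Sigma$ to an arc of an invariant circle $\Sigma'$ of prime ends of $E'$. We use these two models of kind (b). The induced map is bi-Lipschitz, because $h$ changes sizes by a bounded factor.

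Pulling back a corner, we obtain a dense set of points $\xi\in B$ which belong to corners with very small arcs $S$ and $T$. The zooms extend to uniformly bi-Lipschitz maps of a disc. So they send each such corner to an $r$-corner of $E'$, with $r$ independent of the zoom. Thus $H(\xi)$ takes only finitely many values. The arc between two such points $\xi$ is rigid, and Lemma~\ref{rigid} applies.
\end{proof}

For carpets we need the following result. {\em Let $S$ be a Sierpi\'nski carpet which is the Julia set of a hyperbolic rational map. Let $O$ be an open set such that $O\cap S$ is non-empty and connected. If quasiconformal embeddings $\sigma_n$ of $O$, with $\sigma_n^{-1}(S)=O\cap S$, converge locally uniformly to the identity, then $\sigma_n$ is the identity on $O\cap S$ for all large $n$.} This is Merenkov's rigidity theorem for Schottky maps \cite{Me}, applied after Bonk's uniformization \cite{Bo}. Its hypotheses are verified for such carpets in \cite{BLM}.

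\begin{lemma}\label{carpet}
If $E$ is a Sierpi\'nski carpet, then $f$ is intertwined with $g$ or $\bar g$.
\end{lemma}

\begin{proof}
We use the models $\Sigma=E$ and $\Sigma'=E'$. Choose a small neighbourhood $O$ of $x_0$ with $O\cap E$ connected, and a ball $B_1=B(x_0,r_2)\subset O\cap E$.

If extended zooms $H_n$ converge to $H$, then $H^{-1}H_n$ converges to the identity on $O$. The quoted result, transferred from $J(f_E)$ to $E$, shows that $H_n=H$ on $B_1$ for large $n$. By compactness, the restrictions of the zooms to $B_1$ form a finite set.

Choose branches $\phi_1\neq\phi_2$ of the same large order which map $\bar B$ into $B_1$. By (\ref{child}), for each $H$ in our finite set and each $i$, we have $H\phi_i=\chi H_1$ with $H_1$ in the same set. This defines a graph with two edges leaving each vertex. As before, we concatenate two closed paths in both orders. We obtain $H$, words $v_1\neq v_2$ of the same length, and branches $\chi_1,\chi_2$ of the same order with $H\phi_{v_i}=\chi_iH$. Since $H$ is injective, $\chi_1\neq\chi_2$, and Lemma~\ref{twin} applies.
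\end{proof}

\subsection{Completion of the proof of Theorem 1}

It remains to treat the case that $E$ is a Jordan curve. Then so is $E'$. We have $E=\partial\Omega$ and $E'=\partial\Omega'$, and $h$ takes the side of $\Omega$ to the side of $\Omega'$. We use the prime ends of $\Omega$ and $\Omega'$ as models, with $F(t)=pt$ and $G(t)=qt$ on $\R/\Z$. By {\em length} we mean the usual length in $\R/\Z$.

Here there are no corners. Instead we use the other components of the Julia sets, which accumulate on $E$ and $E'$ from outside.

\begin{lemma}\label{length}
On some arc $I$, the map induced by $h$ is bi-Lipschitz with respect to length.
\end{lemma}

\begin{proof}
Fix a small $\eta_0>0$. For $z\notin\bar\Omega'$ close to $E'$, let $\ell(z)$ be the first $n$ with $\dist(g^n(z),E')\geq\eta_0$. By Koebe's theorem,
\begin{equation}\label{level}
\dist(z,E')\asymp|Dg^{\ell(z)}(y)|^{-1}
\end{equation}
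for all $y\in E'$ with $|z-y|\asymp\dist(z,E')$.

Take an annulus outside $\Omega'$, with $E'$ as one boundary curve, which lies within distance $\eta_0$ of $E'$ and misses the postcritical set. Since $J(g)$ is not locally an arc, other components of $J(g)$ accumulate on $E'$, and one of them, $K$, lies in this annulus. It separates the two boundary curves. Otherwise it would lie in a simply connected domain free of postcritical points, and its pullbacks would be arbitrarily small components.

It follows that $\ell$ has uniformly bounded oscillation on connected subsets $X$ of the Fatou set which lie near $E'$ and outside $\bar\Omega'$. Indeed, let $j$ be the minimum of $\ell$ on $X$. The set $g^j(X)$ misses $K$ and has a point outside the annulus. So it is separated from $E'$ by $K$, and $\ell\leq j+O(1)$ on $X$.

Since $E$ is a component of $J(f)$, there are Jordan curves in the Fatou set of $f$ which surround $\bar\Omega$ and lie arbitrarily close to $E$. Fix one of them and pull it back $n$ times along $E$. Over a small arc $I$ in the domain of $h$, we obtain a connected subset $X_n$ of the Fatou set which, for each $t\in I$, contains a point $z$ with
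$$|z-\Pi t|\asymp\dist(z,E)\asymp|Df^n(\Pi t)|^{-1}.$$
Let $n'$ be a value of $\ell$ on $h(X_n)$. By (\ref{level}),
$$|Df^n(\Pi t)|\asymp|Dg^{n'}(h\Pi t)|\quad\text{for all } t\in I .$$
An arc of length $p^{-n}$ at $t$ has size $\asymp|Df^n(\Pi t)|^{-1}$, and similarly for $g$. So $h$ sends every subarc of $I$ of length $p^{-n}$ to an arc of length $\asymp q^{-n'}$. Summing over a partition of $I$ gives $q^{n'}\asymp p^n$, which proves the lemma.
\end{proof}

Choose a point of $I\cap U_0$, where $U_0$ is taken inside $I$, at which this map is differentiable and whose orbit enters $B(x_0,r_1/2)$ infinitely often. Zooms at this point have a limit
$$H(t)=\alpha t+\gamma,\qquad\alpha\neq0 .$$
This map is still bi-Lipschitz with respect to size.

Gibbs measures for multiplication by an integer are known to admit few smooth symmetries; compare Hochman \cite{Ho}. We give a direct proof of what we need.

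\begin{lemma}\label{rational}
The numbers $\alpha$ and $\gamma$ are rational, and $p^s=q^l$ for some $s,l\geq1$.
\end{lemma}

\begin{proof}
Write $e(t)=\exp(2\pi it)$. The function $u=\log|Df\circ\Pi|$ is H\"older continuous on $\R/\Z$. Let $\mathcal L$ be the operator of averaging over the $p$ preimages under $F$, and put $w=\sum_{j\geq1}\mathcal L^j(u-\int u)$. Then
$$u=\textstyle\int u+u_0+w\circ F-w ,$$
where $w$ and $u_0$ are continuous and $\mathcal Lu_0=0$. So the Fourier coefficients $\hat u_0(k)$ vanish when $p\mid k$. If $u_0=0$, then $\nu_a$ does not depend on $a$, contrary to Lemma~\ref{measure}. Hence we can fix $k\geq1$ with $\hat u_0(k)\neq0$.

For an integer $\xi=mp^j$ with $p\nmid m$, put $c(\xi)=\hat u_0(m)$, and put $c(0)=0$. This is the limit of the $\xi$-th Fourier coefficient of $\sum_{j<n}u_0(p^jt)$ as $n\to\infty$. Define $u_0^*$ and $c^*$ in the same way for $g$.

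For each $n$ choose $n'$ with $q^{n'}\asymp p^n$. Since $H$ is bi-Lipschitz for both length and size, we have, uniformly on some arc $I_0$,
$$\sum_{j<n}u_0(p^jt)-\sum_{j<n'}u_0^*\bigl(q^j(\alpha t+\gamma)\bigr)=C_n+O(1),$$
with constants $C_n$. Let $\omega$ be a smooth function supported in $I_0$ with $\int\omega=1$, and let $\hat\omega(\lambda)=\int\omega(t)e(-\lambda t)\,dt$. The integral of the left side against $\omega$ is bounded, because $c$ and $c^*$ are bounded and $\hat\omega$ decreases rapidly. So $C_n$ is bounded.

Multiply the left side by $\omega$ and take a weak limit in $L^2$ as $n\to\infty$. The Riemann--Lebesgue lemma gives
\begin{equation}\label{fourier}
\sum_{\xi\in\Z} c(\xi)\,\hat\omega(\lambda-\xi)-\sum_{\xi\in\Z} c^*(\xi)\,e(\gamma\xi)\,\hat\omega(\lambda-\alpha\xi)\to0\quad\text{as }\lambda\to\infty .
\end{equation}

Take $\lambda=\lambda_j=kp^j$. For a fixed integer $i\neq0$, the power of $p$ dividing $\lambda_j+i$ stays bounded, so $c(\lambda_j+i)\to0$. Therefore the first sum in (\ref{fourier}) tends to $\hat u_0(k)$, and so does the second. It follows that for all large $j$ there is an integer $\xi_j$ such that $\lambda_j-\alpha\xi_j$ is bounded and $|c^*(\xi_j)|$ is bounded below.

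The Fourier coefficients of $u_0^*$ tend to zero. So $\xi_j=m_jq^{l_j}$, where $q\nmid m_j$ and $m_j$ takes finitely many values. The ratios $\xi_{j+1}/\xi_j$ tend to $p$ and lie in a discrete subset of $\R\setminus\{0\}$. Hence they equal $p$ for large $j$.

The bounded sequence $\lambda_j-\alpha\xi_j$ is then eventually multiplied by $p$ at each step, so it is eventually zero. Thus $\alpha$ is rational. Two of the $m_j$ with large indices coincide, which gives $p^s=q^l$. Call this number $M$.

Finally, $c^*(\xi_j+i)\to0$ for each fixed $i\neq0$, so (\ref{fourier}) yields
$$c^*(\xi_j)\,e(\gamma\xi_j)\to\hat u_0(k).$$
Along a progression $j=j_0+ms$ we have $\xi_j=M^m\xi_{j_0}$, and $c^*(\xi_j)$ is constant. So $M^m\xi_{j_0}\gamma$ converges in $\R/\Z$ as $m\to\infty$. Its limit is a repelling fixed point of multiplication by $M$, so the sequence is eventually constant. Hence $\gamma$ is rational.
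\end{proof}

Choose a periodic point $t_0$ of $F$ in the domain of $H$. The point $y_0=H(t_0)$ is rational. Restricting $H$ and composing it with an iterate of $G$, we may assume that $y_0$ is periodic. Let $N\geq 1$ be an integer with $\alpha N\in\Z$. Let $Q$ be a large power of $M$ such that multiplication by $Q$ fixes $t_0$ and $y_0$ in $\R/\Z$. Put
$$\phi_1(t)=t_0+\frac{t-t_0}{Q},\quad \phi_2=\phi_1+\frac NQ,\qquad
\chi_1(y)=y_0+\frac{y-y_0}{Q},\quad \chi_2=\chi_1+\frac{\alpha N}{Q}.$$
These are inverse branches of iterates of $F$ and $G$. They map small arcs about $t_0$ and $y_0$ into themselves, and $H\phi_i=\chi_iH$. By Lemma~\ref{twin}, $f$ is intertwined with $g$ or $\bar g$. This completes the proof of Theorem~\ref{main}. \qed

\section{Real Julia sets and quadratic polynomials}

{\em Proof of Corollary \ref{real}.} By Theorem~\ref{cantor} applied to $g$, the map $f$ is intertwined with $g$ or $\bar g$. So a piece of $J(f)$ is a conformal or anticonformal image of a piece of $J(g)$, and it lies in an analytic arc. By \cite{EvS}, $J(f)$ lies in a circle. This circle is invariant, so the multipliers of the cycles on it are real. \qed

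\medskip
It is essential here that the real set is a Julia set. Every hyperbolic Cantor Julia set of dimension less than $1$ is Ahlfors regular, and so it admits a bi-Lipschitz embedding in the real line \cite{MS}.

\medskip\noindent
{\em Proof of Corollary \ref{quad}.} Only necessity needs proof. Put $f=z^2+c$ and $g=z^2+c'$. The set $J(f)$ is not a Jordan curve. By Theorem~\ref{main}, after replacing $c'$ by $\bar c'$ if necessary, $f$ and $g$ are intertwined, and $c,c'\notin\{0,-2\}$.

Such quadratic polynomials and their iterates are not generalized Latt\`es maps in the sense of Pakovich; see \cite[\S2]{Zh}. By his description of invariant curves \cite[Theorem 1.1]{Pa}, either some iterates $f^n$ and $g^n$ are conjugate, or there are decompositions
$$f^n=X_1\circ Y_1,\qquad g^n=X_2\circ Y_2,\qquad Y_1\circ X_1=Y_2\circ X_2 .$$
By Ritt's theory, a right factor of a polynomial is determined by its degree up to a M\"obius map. So $Y_1\circ X_1$ is conjugate to $f^n$, and $Y_2\circ X_2$ is conjugate to $g^n$.

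In both cases $f^n$ and $g^n$ are conjugate, and we may take $n\geq2$. These polynomials are monic and centered, so the conjugacy is $z\mapsto\zeta z$. The coefficients of $z^{2^n-2}$ give $c'=\zeta^{-2}c$. Those of $z^{2^n-4}$ then give $\zeta^2=1$. Thus $c'=c$. \qed

\begin{example}
{\rm The map $h$ need not be conformal, or even differentiable on the Julia set. Let $J$ be the Cantor Julia set of $z^2+c$, and let $\phi_1,\phi_2$ be the two inverse branches. Choose infinitely many disjoint sets $\phi_u(J)$ which accumulate at a fixed point, for instance those with $u=1^k2$. On any collection of them apply $\phi_u\circ(-\mathrm{id})\circ\phi_u^{-1}$, and leave the rest of $J$ fixed. By bounded distortion this is a bi-Lipschitz map of $J$ onto itself. If infinitely many of the sets are moved and infinitely many are not, it is not differentiable at the fixed point.}
\end{example}

\begin{example}
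{\rm The Hausdorff dimension of the Julia set of $z^2+c$ is real analytic in $c$ on each component of the set of hyperbolic parameters \cite{Ru}. So every such component contains a curve along which the dimension is constant and the Julia sets are quasiconformally equivalent. In the main cardioid, all these Julia sets are bi-Lipschitz equivalent. In any other component, Corollary~\ref{quad} shows that two of them satisfy (i) only if the parameters are equal or complex conjugate.}
\end{example}

\begin{example}
{\rm In Theorem~\ref{main} one cannot replace intertwining by conjugacy. If $f=A\circ B$ is hyperbolic, then so is $g=B\circ A$, and $B^{-1}(J(g))=J(f)$. So the two Julia sets have conformally equivalent pieces, although in general $f$ and $g$ are not conjugate.}
\end{example}

\begin{thebibliography}{99}
\bibitem{Bo} M. Bonk, Uniformization of Sierpi\'nski carpets in the plane, Invent. Math., 186 (2011) 559--665.
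\bibitem{BLM} M. Bonk, M. Lyubich and S. Merenkov, Quasisymmetries of Sierpi\'nski carpet Julia sets, Adv. Math., 301 (2016) 383--422.
\bibitem{CP} D. Cooper and T. Pignataro, On the shape of Cantor sets, J. Differential Geom., 28 (1988) 203--221.
\bibitem{DFG} R. Dujardin, C. Favre and T. Gauthier, When do two rational functions have locally biholomorphic Julia sets?, Trans. Amer. Math. Soc., 376 (2023); arXiv:2201.04116.
\bibitem{EvS} A. Eremenko and S. van Strien, Rational maps with real multipliers, Trans. Amer. Math. Soc., 363 (2011) 6453--6463.
\bibitem{FM1} K. Falconer and D. Marsh, Classification of quasi-circles by Hausdorff dimension, Nonlinearity, 2 (1989) 489--493.
\bibitem{FM2} K. Falconer and D. Marsh, On the Lipschitz equivalence of Cantor sets, Mathematika, 39 (1992) 223--233.
\bibitem{Fa} P. Fatou, Sur les \'equations fonctionnelles. Troisi\`eme m\'emoire, Bull. Soc. Math. France, 48 (1920) 208--314.
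\bibitem{Ge} F. Gehring, Injectivity of local quasi-isometries, Comment. Math. Helv., 57 (1982) 202--220.
\bibitem{Ha} W. Hayman, Multivalent functions, second edition, Cambridge Univ. Press, 1994.
\bibitem{Ho} M. Hochman, Geometric rigidity of $\times m$ invariant measures, J. Eur. Math. Soc., 14 (2012) 1539--1563.
\bibitem{In} H. Inou, Extending local analytic conjugacies, Trans. Amer. Math. Soc., 363 (2011) 331--343.
\bibitem{JX} Z. Ji and J. Xie, Local rigidity of Julia sets, arXiv:2302.02562.
\bibitem{Le} G. Levin, Symmetries on the Julia set, Math. Notes, 48 (1990) 1126--1131.
\bibitem{LP} G. Levin and F. Przytycki, When do two rational functions have the same Julia set?, Proc. Amer. Math. Soc., 125 (1997) 2179--2190.
\bibitem{Lu} Y. Luo, On the inhomogeneity of the Mandelbrot set, Int. Math. Res. Not. (2021).
\bibitem{MS} P. Mattila and P. Saaranen, Ahlfors--David regular sets and bilipschitz maps, Ann. Acad. Sci. Fenn. Math., 34 (2009) 487--502.
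\bibitem{MPU} R. D. Mauldin, F. Przytycki and M. Urba\'nski, Rigidity of conformal iterated function systems, Compositio Math., 129 (2001) 273--299.
\bibitem{Mc} C. McMullen, Automorphisms of rational maps, in: Holomorphic functions and moduli I, Springer, NY, 1988, 31--60.
\bibitem{Me} S. Merenkov, Local rigidity for hyperbolic groups with Sierpi\'nski carpet boundaries, Compositio Math., 150 (2014) 1928--1938.
\bibitem{Mi} N. Mihalache, Julia and John revisited, Fund. Math., 215 (2011) 67--86.
\bibitem{Pa} F. Pakovich, Invariant curves for endomorphisms of $\mathbb P^1\times\mathbb P^1$, Math. Ann., 385 (2023); arXiv:1904.10952.
\bibitem{PU} F. Przytycki and M. Urba\'nski, Conformal fractals: ergodic theory methods, Cambridge Univ. Press, 2010.
\bibitem{Ru} D. Ruelle, Repellers for real analytic maps, Ergodic Theory Dynam. Systems, 2 (1982) 99--107.
\bibitem{Su} D. Sullivan, Quasiconformal homeomorphisms in dynamics, topology, and geometry, Proc. Internat. Congress Math. (Berkeley, 1986), 1216--1228.
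\bibitem{Wh} G. Whyburn, Topological characterization of the Sierpi\'nski curve, Fund. Math., 45 (1958) 320--324.
\bibitem{Xi} L.-F. Xi, Lipschitz equivalence of self-conformal sets, J. London Math. Soc., 70 (2004) 369--382.
\bibitem{Zh} G.-R. Zhang, On the multiplier spectrum of polynomials, arXiv:2511.13437.
\end{thebibliography}
\end{document}
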